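\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\D{\mathfrak{D}}
\def\a{\alpha}
\def\b{\beta}
\def\s{\sigma}
\def\dn{^{\downarrow}}
\def\nat{^{\natural}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title{\bf Torsion Subgroups of Combable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

We show that a combable group can contain a finitely generated infinite torsion subgroup. The first Grigorchuk group and every Gupta--Sidki $p$-group embed in groups that admit a synchronous combing by uniform quasi-geodesics. The ambient groups are of type $F_\infty$ and have quadratic Dehn function.

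\section{Introduction}

Let $G$ be a finitely generated group with word metric $\dist$. A \textit{combing} of $G$ assigns to each $g\in G$ a path $p_g:\N\to G$, which starts at $1$ and equals $g$ from some time $T_g$ on, so that for some constant $K$
$$\dist(p_g(t),p_g(t+1))\leq K,\qquad \dist(p_g(t),p_h(t))\leq K$$
for all $t$ and all $g,h$ with $\dist(g,h)\leq1$. The combing is \textit{quasi-geodesic} if also
$$\dist(p_g(t),p_g(t'))\geq |t-t'|/K-K\qquad\text{for all } t,t'\leq T_g.$$
Some authors call a group \textit{combable} if it has a combing [1], while others require the combing to be quasi-geodesic [8]. The groups constructed here are combable in both senses.

Combability is a coarse form of nonpositive curvature, shared by hyperbolic, CAT(0) and automatic groups. A group with a quasi-geodesic combing is of type $F_\infty$ and has at most quadratic Dehn function [1], [8]. The converse of the latter statement is false: Stallings' group has quadratic Dehn function [7] and is not of type $F_3$.

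It is natural to ask how much nonpositive curvature is needed to exclude infinite torsion subgroups. Hyperbolic groups have none [10]. Hou, Izeki, Ji, Karlsson and Wu recently proved that CAT(0) groups have none [15], answering a question of Swenson. In the other direction, Olshanskii and Sapir embedded free Burnside groups in groups with polynomial Dehn function [17]. Wagner lowered the bound to cubic [21] and then to quadratic [22]. Those constructions use $S$-machines to control the area of loops, and they do not provide a combing. To our knowledge, no combable group with a finitely generated infinite torsion subgroup has appeared in the literature.

\begin{theorem}\label{main}
Let $\Gamma$ be the first Grigorchuk group, or the Gupta--Sidki $p$-group for an odd prime $p$. Then $\Gamma$ embeds in a group with a quasi-geodesic combing. In particular, there are combable groups containing finitely generated infinite torsion subgroups.
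\end{theorem}

These groups $\Gamma$ are finitely generated infinite $p$-groups [11], [14], and the Grigorchuk group has intermediate growth [12]. We obtain:

\begin{corollary}\label{cor}
For every prime $p$, some group of type $F_\infty$ with quadratic Dehn function and contractible asymptotic cones contains a finitely generated infinite $p$-group. Moreover, a group with a quasi-geodesic combing can contain a subgroup of intermediate growth.
\end{corollary}

So the theorem of [15] does not extend from CAT(0) groups to combable groups, and the torsion phenomenon of [21] and [22] occurs under a much stronger curvature condition. Our torsion subgroups have unbounded exponent, and we do not embed the free Burnside groups. We also do not claim that the combing is a bicombing or an automatic structure.

The ambient group is $G\times\Z$, where $G$ is a Thompson-like group of automorphisms of a tree with dense branching. An element of $G$ is a hierarchical subdivision of this tree. We comb it by sending a pointer around the hierarchy and putting each part in standard form as the pointer leaves. There are two difficulties. First, the pointer and the top of the hierarchy must both stay within reach of a bounded number of generators. Section 2 provides the tool for this. Second, the generators of $\Gamma$ change the hierarchy at unbounded depth. We define them so that they commute with reparametrizations of an arc, and we use Section 2 on two levels so that the affected arc always consists of boundedly many pieces.

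Several ideas come from earlier work. The group $G$ combines a rooted version of Tarocchi's dendrite groups [20], which are rearrangement groups in the sense of Belk and Forrest [5], with R\"over's idea of adjoining the Grigorchuk group to a Thompson group [18]. The finite groups $A$ and $B$ below are modelled on the generators of the mother group of [4], and the graph of patchworks on the complexes of Stein and Farley (see [9]). From the theory of data structures we borrow recursive slow-down [16], clusters with two boundary points [2], and preferred paths [19]. The only deep result used in constructing the combing is Guba's theorem on the Dehn function of Thompson's group $F$ [13].

\section{Bracketings}

\subsection{The metric} \

A \textit{bracketing} of a finite sequence of distinct \textit{items} is a full parenthesization of it, that is, an ordered binary tree with these items as leaves. The empty sequence has the empty bracketing. The product $\b\b'$ joins two bracketings under a new root, and empty factors are ignored. The \textit{subterms} of $\b$ are its parenthesized subwords, including $\b$ and the single items.

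Let $d(\b,\b')$ be the number of subterms that occur in exactly one of $\b,\b'$. This is a metric, even on bracketings of different sequences. We use three evident properties.

\begin{itemize}
\item If $\b$ is a product of $\b_1,\dots,\b_k$ and $\b'$ is a product of $\b_1',\dots,\b_k'$, associated in any way, then $d(\b,\b')\leq 2k+\sum d(\b_i,\b_i')$.
\item If $d(\b,\b')\leq k$, then each of $\b,\b'$ is a product of at most $k+1$ factors: the maximal common subterms, and the items missing from the other.
\item Substituting fixed bracketings for the items does not increase the distance between two bracketings of the same sequence.
\end{itemize}

\begin{lemma}\label{fill}
There is a constant $C_1$, and for every $C$ a constant $C'$, such that the following hold for the bracketings of any one sequence.

(1) Two bracketings at distance $k$ are joined by a path of at most $C_1k$ steps, each of size at most $C_1$.

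(2) Let $\ell\geq1$ and $M\geq C'\ell^2$. Assign bracketings to the boundary points of the grid $\{0,\dots,M\}^2$ so that adjacent values are at distance at most $C$, and at most $\ell$ adjacent pairs have distinct values. Then the assignment extends to the grid so that adjacent values are at distance at most $C'$.
\end{lemma}

\begin{proof}
In Thompson's group $F$, word length is at most a constant times the number of carets in a tree pair diagram [6], and the Dehn function is quadratic [13].

Suppose there are $n$ items. Fix a partition of $[0,1]$ into standard dyadic intervals $J_1,\dots,J_n$, and irrational points $x_i\in J_i$. A bracketing $\b$ determines another standard dyadic partition. Let $g_\b\in F$ send its $i$-th interval affinely onto $J_i$. Then $g_\b^{-1}g_{\b'}$ has a diagram with at most $d(\b,\b')$ carets.

Conversely, send $g\in F$ to the bracketing that records how repeated halving of $[0,1]$ separates the points $g^{-1}(x_i)$. This sends $g_\b$ to $\b$. Multiplying $g$ on the right by a standard generator only reassociates at most four subterms. So the bracketings form a Lipschitz retract of $F$, with constants independent of $n$. This proves (1) and reduces (2) to the same statement for $F$.

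Enlarge the generating set of $F$ so that the boundary steps are generators. The boundary assignment is then $\omega_0\circ\psi$, where $\omega_0$ is a closed edge path of length at most $\ell$, and $\psi$ is a monotone $1$-Lipschitz map of $[0,4M]$ onto its domain. Collapse a van Kampen diagram of minimal area one cell or edge at a time. This gives loops $\omega_0,\dots,\omega_N$ at one base point, the last one constant, in which consecutive loops differ by exchanging subpaths of bounded length. Both $N$ and the lengths of these loops are $O(\ell^2)$, so we may assume they are at most $M$.

Round real arguments down, and let $\omega_y(x)$ be the base point when $y>N$ or $x$ exceeds the length of $\omega_y$. Then $(x,y)\mapsto\omega_y(x)$ is coarsely Lipschitz, with constants depending only on $C$. Consider a grid point at distance $\theta M/8$ from the boundary, with radial projection $u\in[0,4M]$ to the boundary. Give it the value $\omega_0((1-\theta)\psi(u)+\theta u)$ if $\theta\leq1$, the value $\omega_{(\theta-1)M}(u)$ if $1\leq\theta\leq2$, and the base point otherwise. This is the required extension.
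\end{proof}

\subsection{Bracketings of intervals} \

\begin{lemma}\label{deque}
There are a constant $K$ and bracketings $D(p,q)$ of $(p+1,\dots,q)$, for all integers $p\leq q$, such that
$$d(D(p,q),D(p',q'))\leq K(|p-p'|+|q-q'|).$$
\end{lemma}

\begin{proof}
We find $K$ and $M=2^m$ such that a solution for $0\leq p\leq q\leq N$ with constant $K$ yields a solution for $0\leq p\leq q\leq MN$ with the same constant. The case $N=1$ is trivial, so translation and a diagonal argument then finish the proof. Below, `bounded' means bounded independently of $K$, $M$ and $N$.

Let $E_i$ be the block $(iM+1,\dots,(i+1)M)$, and regard the given $D(i,j)$ as a bracketing of $E_i,\dots,E_{j-1}$. For $j-i\geq3$, Lemma \ref{fill}(1) gives paths
\begin{align*}
h_{i,j}&\ \text{ from } D(i+1,j-1)\text{ to } E_{i+1}D(i+2,j-1),\\
v_{i,j}&\ \text{ from } D(i+1,j-1)E_{j-1}\text{ to } D(i+1,j),
\end{align*}
with $O(K)$ steps of bounded size. Pad them with stationary steps to length $M$.

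Consider the square $Q_{ij}$ of pairs $(p,q)\in[iM,(i+1)M]\times[jM,(j+1)M]$ with $p\leq q$. If $j-i\geq4$, label its bottom, top, left and right sides by
$$h_{i,j}E_{j-1},\qquad h_{i,j+1},\qquad v_{i,j},\qquad E_{i+1}v_{i+1,j}.$$
All values are bracketings of $E_{i+1},\dots,E_{j-1}$. They agree at three corners. At the bottom right corner they differ by one reassociation, and we choose either. If $M$ exceeds a suitable constant times $K^2$, Lemma \ref{fill}(2) extends this labelling to a map $\Phi_{ij}$ on $Q_{ij}$ with bounded steps. If $j-i\leq3$, let $\Phi_{ij}$ be any constant bracketing of the blocks strictly between $E_i$ and $E_j$.

Bracket each block as a perfect binary tree. To $(p,q)\in Q_{ij}$ assign the product of three factors: the tree of $E_i$ restricted to the items in $(p,q]$, the bracketing $\Phi_{ij}(p,q)$ with the trees of the blocks substituted, and the tree of $E_j$ restricted to $(p,q]$. If $i=j$, use only the first factor.

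A unit step inside $Q_{ij}$ changes the outer factors by $O(m)$ and the middle factor by a bounded amount. On a common side of two squares, the two assignments are products of the same boundedly many factors, up to the reassociation at a corner. So they are at bounded distance. Choosing one value at each point gives a solution with constant at most $C_2m$, where $C_2$ is absolute. Take $K=C_2m$, with $m$ so large that $2^m$ exceeds the required multiple of $K^2$.
\end{proof}

\subsection{Bracketings of paths in a tree} \

Let $T$ be a finite rooted ordered tree with $n$ edges. No bound on the degrees is assumed. The \textit{tour} of $T$ is its depth-first walk, at times $0,\dots,2n$. Let $h(t)$ be the depth of the vertex visited at time $t$.

\begin{lemma}\label{tour}
One can choose a bracketing $\b_T(t)$ of the edges on the path from the root to the vertex visited at time $t$, depending only on $t$ and the isomorphism type of $T$, so that for an absolute constant $K'$:

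(1) $d(\b_T(t),\b_T(t+1))\leq K'$;

(2) if at time $t$ the tour is in the subtree $T'$ rooted at a child of the root, and $t'$ is the corresponding time in the tour of $T'$, then $d(\b_T(t),\b_{T'}(t'))\leq K'$.
\end{lemma}

\begin{proof}
For each power of two $S$, we define the \textit{$S$-marks} of $T$ recursively. They form a maximal set of integer times in $[S,2n-S]$ that pairwise differ by at least $S$. Start with the $S$-marks of the subtrees at the children of the root, viewed as times in the tour of $T$, and add further times greedily from left to right. Consecutive marks are less than $2S$ apart. If $T'$ occupies the times $[u,u']$, then by maximality $T$ and $T'$ have the same $S$-marks in $[u+S,u'-S]$.

Put $h=h(t)$, so that $h\leq t\leq 2n-h$. For $h\leq1000$ choose any bracketing. Otherwise number the edges of the path $1,\dots,h$ from the root. The \textit{anchor} of edge $i$ is the pair $(S,\tau)$, where $S$ is a power of two and $\tau<\tau^+$ are consecutive $S$-marks with
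\begin{equation}\label{anchor}
100S\leq h+i<200S,\qquad \tau\leq t+i/2<\tau^+.
\end{equation}
Here $h/200<S\leq h/50$, so these marks exist and lie in $[t-2S,t+h/2+2S]$. The edges with a given anchor form an interval, and at most $300$ anchors occur. If the edges with anchor $(S,\tau)$ are $i_0+1,\dots,i_1$, bracket them as $D(i_0-h(\tau),i_1-h(\tau))$. Let $\b_T(t)$ be the product of these bracketings.

When $t$ increases by one, $h$ changes by one. By (\ref{anchor}), the interval belonging to each anchor gains or loses boundedly many edges at its ends. So (1) follows from Lemma \ref{deque}.

In the situation of (2), the time $t$ is at least $h-1$ away from both $u$ and $u'$. So the relevant marks are the same in $T$ and $T'$. Passing to $T'$ lowers $h$, $i$ and $h(\tau)$ by one. Again each interval changes by boundedly many edges, while the number $i-h(\tau)$ attached to a given edge and anchor is unchanged. So (2) also follows from Lemma \ref{deque}.
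\end{proof}

\section{The group $G$}

Fix $r\geq2$, let $X=\{0,\dots,r-1\}$, and let $Y=X\cup\{s\}$ for a new letter $s$. From now on, `bounded' means bounded in terms of $r$.

\subsection{The tree and its labels} \

Start with the arc $[0,1]$, called the \textit{axis}. At each dyadic point of its interior attach $r-1$ copies of $[0,1]$ by their initial points. Repeat on all new arcs, indefinitely, and let $\D$ be the union. Denote the points $0,\frac12,1$ of the axis by $o,c,e$. Order $\D$ by declaring $z\leq z'$ if $z$ lies on the arc from $o$ to $z'$. Each branch point has $r$ outgoing directions, indexed by $X$, with $0$ continuing along the arc through that point.

A \textit{branch} is $\D$ itself, or a branch point together with everything beyond it in one outgoing direction. A \textit{segment} is obtained from a branch by removing everything strictly beyond one of its interior branch points, called the \textit{far end}. A \textit{cluster} is a branch or a segment. It \textit{starts} at its least point, and its \textit{ends} are this point and the far end, if there is one.

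Define embeddings $\s_y:\D\to\D$ for $y\in Y$. The maps $\s_s$ and $\s_0$ send the axis affinely onto its first and second halves, and carry the attached subtrees along. For $x\neq0$, the map $\s_x$ identifies $\D$ with the branch at $c$ in direction $x$. For a word $w$ over $Y$, let $\s_w$ be the corresponding composition, and call $\s_w(\D)$ the \textit{cell} $w$. It is a segment if $w$ has the form $us0^k$, and a branch otherwise. Every branch point equals $\s_w(c)$ for a unique $w$.

Let $A=\mathrm{Sym}(X)$ act on $\D$ by $\a\s_s=\s_s$ and $\a\s_x=\s_{\a(x)}$. Given $\pi\in A$ with $\pi(0)=0$, and $\a_x\in A$ for $x\neq0$, let $b$ be the automorphism of $\D$ that fixes the axis pointwise and satisfies
\begin{equation}\label{b}
b\s_s=\s_sb,\qquad b\s_0=\s_0b,\qquad b\s_x=\s_{\pi(x)}\a_x\quad(x\neq0).
\end{equation}
Thus $b$ acts in the same way at every dyadic point of the axis. These automorphisms form a finite group $B$. The elements of $A\cup B$ are called \textit{labels}. They fix $c$ and permute the cells.

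\subsection{Charts} \

A \textit{chart} is an order isomorphism $f$ from $\D$ onto a cluster such that:
\begin{itemize}
\item $f(e)$ is the far end if the cluster is a segment;
\item for every sufficiently long $w$, we have $f\s_w=\s_v\lambda$ for some word $v$ and label $\lambda$.
\end{itemize}
We speak of \textit{branch charts} and \textit{segment charts} according to the image. The \textit{nodes} of $f$ are the charts $f\s_w$, its \textit{children} are the $f\s_y$, its \textit{stem} is $f\s_s$, and its \textit{centre} is $f(c)$. Its \textit{frame} $\varphi(f)\in A$ sends $x$ to the direction in which $f\s_x$ leaves the centre.

Let $G$ be the set of charts with image $\D$. For labels $\lambda,\lambda'$ and $y\in Y$, the map $\lambda\lambda'\s_y$ has the form $\s_{y'}\lambda''$ with $\lambda''$ a label. So $G$ is closed under composition and acts on charts from the left. For $\xi\in G$ there is a finite subdivision of $\D$ into cells $w$ such that
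\begin{equation}\label{pieces}
\xi\s_w=\s_{w'}b_w,\qquad b_w\in B,
\end{equation}
because a label from $A$ disappears after one more subdivision. The cells $w'$ also subdivide $\D$. Hence $\xi^{-1}\in G$, and $G$ is a group.

We fix the element $\mu\in G$ defined by
$$\mu\s_{ss}=\s_s,\quad \mu\s_{s0}=\s_{0s},\quad \mu\s_0=\s_{00},\quad \mu\s_{sx}=\s_x,\quad \mu\s_x=\s_{0x}\quad(x\neq0).$$
It reparametrizes the axis and carries the attached subtrees along. So it commutes with $B$, has infinite order, and moves $c$.

\subsection{Patchworks} \

A \textit{patchwork} is a finite set of charts whose images meet only at their ends. There are three \textit{moves} on patchworks: \textit{split} a chart into its children, \textit{glue} the children of a chart back into that chart, and replace a chart $f$ by $fb$ with $b\in B$. Let $\rho$ be the resulting graph distance. We identify a chart $f$ with $\{f\}$. Note that $\rho(f,f\a)\leq2$ for a branch chart $f$ and $\a\in A$, and that $\rho(f,f\mu)\leq4$ for every chart $f$. The graph is locally finite and $G$-invariant, so $\rho$ restricts to a left-invariant metric on $G$ with finite balls.

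A \textit{junction} of a patchwork is a branch point at which one chart ends and $r$ charts start. It is \textit{free} if at most one of these $r$ charts is a segment chart. At a free junction we may glue, using any frame that sends $0$ to the direction of the outgoing segment if there is one.

\begin{lemma}\label{small}
Let $U$ be a cluster, and let $U'\subset U$ be a cluster or empty. A patchwork that covers $U\setminus U'$ (up to ends) and has no free junction consists of at most $7r$ charts. If $U=\D$ and $U'$ is empty, it is a single element of $G$.
\end{lemma}

\begin{proof}
Every end of a chart is a junction or one of the at most four ends of $U$ and $U'$. Two segments start at each junction. Following them outward, we find ends of $U$ or $U'$ in two different outgoing directions. At most three points have this property, and none does in the special case. At most $r$ charts start at any point.
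\end{proof}

\subsection{Standard and flat charts} \

Let $R_w$ be the branch that contains the cell $w$ and starts at the same point. Define a chart $\kappa_w$ with image $R_w$ by induction on the number of letters $s$ in $w$. If the cell $w$ is a branch, put $\kappa_w=\s_w$. If $w=us0^k$, put
$$\kappa_w\s_s=\s_w,\qquad \kappa_w\s_x=\kappa_{ux}\quad(x\in X).$$
Every branch $R$ equals $R_v$ for a unique word $v$ not ending in $s$, and we put $\kappa(R)=\kappa_v$. In particular $\kappa(\D)=1$. The charts $\s_w$ and $\kappa(R)$ are called \textit{standard}.

\begin{lemma}\label{kappa}
(1) Children of standard charts are standard.

(2) $\rho(\kappa_{ws},\kappa_w)\leq4$.

(3) Every cell contained in $R$ is the image of a node of $\kappa(R)$.

(4) If $\s_w$ is a node of depth $k$ of $\kappa(R)$, then $w$ ends in at most $k$ letters $s$.
\end{lemma}

\begin{proof}
Parts (1) and (4) are immediate from the definition. For (2), if the cell $w$ is a branch then $\kappa_{ws}=\kappa_w$. If $w=us0^k$, two splits turn each of $\kappa_{ws},\kappa_w$ into the children of $\s_w$ together with the charts $\kappa_{ux}$.

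For (3), we may assume $R=R_v$ with $v=us0^k$ and $k\geq1$. A cell containing $\s_u(c)$ in its interior contains the cell $u$, which does not lie in $R$. So each cell in $R$ lies in the cell $v$ or in some $R_{ux}$, and induction applies.
\end{proof}

A segment chart is \textit{flat} if it lies in $gB$ for a standard chart $g$. A branch chart is \textit{flat} if it lies in $gBA$ for a standard chart $g$. If $g$ can be taken of the form $\s_w$, the chart is \textit{very flat}. By (\ref{b}), both properties pass to children, and all but finitely many nodes of any chart have both.

Call a node $f\s_u$ \textit{axial} in $f$ if $u$ is a word in $s$ and $0$. Its children $f\s_{ux}$ with $x\neq0$ are \textit{lateral} in $f$.

\begin{lemma}\label{flat}
Let $f$ be a chart and $b\in B$. The nodes of $f$ and $fb$ have the same images. Nodes with the same image are both flat or both non-flat, with at most two exceptions, which are axial branch nodes. The same holds for very flat nodes.
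\end{lemma}

\begin{proof}
Passing from $f$ to $fb$ multiplies axial nodes on the right by $b$ and lateral nodes by elements of $A$. All other nodes are unchanged. So flatness can change only at the nodes $f\s_0^k$ of a branch chart $f$. If such a node $h$ is flat, then (\ref{b}) shows that $h\s_0^2\in gB$ for a standard $g$, so $h\s_0^2b$ is flat. By symmetry, the first flat node in this sequence moves by at most two places. The proof for very flat nodes is identical.
\end{proof}

\section{Sweeps}

\subsection{Sides and loads} \

Throughout this subsection, $g$ denotes the stem of a chart $f$, and $g_0,\dots,g_{r-1}$ denote its other children, indexed by the \emph{direction} in which they leave the centre. Put $j=\varphi(f)(0)$, so that $g_j=f\s_0$.

For a branch chart $f$ with image $R$, put $f\nat=\kappa(R)\varphi(f)$. For a segment chart $f$, put $f\nat=\kappa(R)$, where $R$ is the branch that begins with the image of $f$.

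For a segment chart $f$, define a chart $f\dn$ with the same image. If $f$ is flat, put $f\dn=f\mu$. Otherwise obtain $f\dn$ from $f$ by replacing $g$ with $g\dn$, $g_j$ with $g_j\dn$, and $g_k$ with $g_k\nat$ for all $k<j$. We have
\begin{equation}\label{equiv}
(f\a)\nat=f\nat\a\ \text{ for branch charts},\qquad (fb)\dn=f\dn b\ \text{ for segment charts}.
\end{equation}
The first identity holds because $\varphi(f\a)=\varphi(f)\a$. The second holds for flat $f$ because $\mu$ commutes with $b$. It follows in general by induction from (\ref{b}) and the first identity.

A branch chart has one \textit{side}, denoted by the same letter. A segment chart $f$ has a \textit{down side} $f^-$ and an \textit{up side} $f^+$. Each side has an ordered list of children:
\begin{align*}
f&:\quad g^-,\ g_0,\dots,g_{r-1},\ g^+ &&(f\text{ a branch chart}),\\
f^-&:\quad g^-,\ g_0,\dots,g_{j-1},\ g_j^-,\\
f^+&:\quad g_j^+,\ g_{j+1},\dots,g_{r-1},\ g^+.
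\end{align*}
This is the order in which they are met by a depth-first walk in $\D$ that takes outgoing directions in increasing order. It depends only on the images of the charts. The \textit{region} $U(q)$ of a side $q$ is the image of its chart, except that for an up side it is the whole branch beginning with this image.

Each edge from a side $q$ of $f$ to a child $q'$ carries a \textit{load}, which is a patchwork covering $U(q)\setminus U(q')$:
\begin{itemize}
\item if $q'=g^-$, the load is $\{g_0,\dots,g_{r-1}\}$;
\item if $q'$ is a side of $g_i$, the load is $\{g\dn\}\cup\{g_k\nat:k<i\}\cup\{g_k:k>i\}$;
\item if $q'=g^+$, the load is empty.
\end{itemize}
Each side also has two patchworks covering its region:
$$\begin{array}{l|l|l}
q&\In(q)&\Out(q)\\ \hline
\text{branch chart }f&\{f\}&\{\kappa(U(q))\}\\
f^-&\{f\}&\{f\dn\}\\
f^+&\{f\dn\}\cup\{\kappa(R):R\text{ starts at }f(e)\}&\{\kappa(U(q))\}
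\end{array}$$

\begin{lemma}\label{local}
Let $q$ be a side of a non-flat chart, with children $q_1,\dots,q_k$ and loads $L_1,\dots,L_k$. Each of the following pairs is at bounded distance:
\begin{itemize}
\item $\In(q)$ and $L_1\cup\In(q_1)$;
\item $L_i\cup\Out(q_i)$ and $L_{i+1}\cup\In(q_{i+1})$;
\item $L_k\cup\Out(q_k)$ and $\Out(q)$.
\end{itemize}
\end{lemma}

\begin{proof}
The first pair differs by splitting $f$ or $f\dn$. The second differs only by exchanging some charts $\kappa(R)$ with charts $\kappa(R)\a$. The third differs by splitting $f\dn$ if $q=f^-$, and is a pair of equal patchworks otherwise.
\end{proof}

\subsection{Moments} \

For a side $q$, let $T(q)$ be the finite ordered tree consisting of $q$ and, recursively, the children of all sides of non-flat charts. We define a list of \textit{moments} of $q$. Each moment is a vertex of $T(q)$ together with a patchwork covering its region, called the \textit{tail}.

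The list begins with the \textit{entry} $(q,\In(q))$ and ends with the \textit{exit} $(q,\Out(q))$. If the chart of $q$ is not flat, the lists of the children are placed in between, in order. If $q$ is the up side of a flat chart whose image is the cell $vs^k$, with $v$ not ending in $s$, we place in between the \textit{carry moments}
$$(q,\kappa_{vs^k}),\ (q,\kappa_{vs^{k-1}}),\ \dots,\ (q,\kappa_v).$$
In the remaining cases nothing is placed in between. At a side of a flat chart, consecutive tails are at bounded distance, by the definitions and Lemma \ref{kappa}(2).

Entries and exits correspond to first and last visits in the tour of $T(q)$, and carry moments to the visit to their leaf. Consecutive moments are at most two steps apart in the tour.

\subsection{Terms} \

Call an edge of $T(q)$ a \textit{spine edge} if it joins a branch chart $f$ to $f\s_0$, an \textit{arc edge} if it joins two sides of segment charts, and a \textit{switch} otherwise. The components left after deleting the switches are the \textit{runs}. A run is a path of spine edges or a tree of arc edges. Let $\widehat T(q)$ be the ordered tree obtained by contracting each run. The tour of $T(q)$ induces, with pauses, the tours of $\widehat T(q)$ and of all runs.

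For a branch chart $f$ and large $k$, the image of $f\s_0^k$ is a cell $v$, and $\nu(f)=|v|-k$ does not depend on $k$. We have $\nu(f\s_0)=\nu(f)+1$ and $\nu(fb)=\nu(f)$ for $b\in B$.

Fix a time in the tour of $T(q)$. The path from $q$ to the current vertex has the form $P_0\epsilon_1P_1\cdots\epsilon_mP_m$, where the $\epsilon_i$ are switches and each $P_i$ lies in a run. Define a bracketing $\b_i$ of $P_i$ as follows. If $P_i$ consists of $k$ spine edges starting at $f$, use $D(\nu(f),\nu(f)+k)$. If it lies in a tree of arc edges, use Lemma \ref{tour} for that tree at its current time.

Now bracket $(\epsilon_1,\dots,\epsilon_m)$ by Lemma \ref{tour} applied to $\widehat T(q)$, substitute $\b_{i-1}\epsilon_i$ for each $\epsilon_i$, and multiply on the right by $\b_m$. The result is a bracketing of the whole path, called the \textit{term} at this time.

\begin{lemma}\label{term}
(1) Terms at consecutive times are at bounded distance.

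(2) If the current vertex lies in $T(q')$ for a child $q'$ of $q$, then the terms computed in $T(q)$ and in $T(q')$ are at bounded distance.
\end{lemma}

\begin{proof}
While the tour is beyond $\epsilon_i$, the tour of the preceding run is paused, so $\b_{i-1}$ is constant. A step inside a run changes only $\b_m$, by a bounded amount. A step across a switch changes the outer bracketing by a bounded amount, and turns $\b_m$ into a factor of the last substituted item or conversely. This proves (1).

For (2), if the edge to $q'$ is a switch, apply Lemma \ref{tour}(2) to $\widehat T(q)$. Otherwise, among the $\b_i$ only $\b_0$ changes, and it changes by a bounded amount by Lemma \ref{deque} or Lemma \ref{tour}(2). If $m\geq1$, the subtree below $\epsilon_1$ is rooted at a child of the root in both $\widehat T(q)$ and $\widehat T(q')$. By Lemma \ref{tour}(2), both outer bracketings are at bounded distance from the bracketing for this subtree. In particular only boundedly many of their subterms contain $\epsilon_1$, and (2) follows.
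\end{proof}

\subsection{States} \

We evaluate a bracketing $\b$ of consecutive edges to a patchwork $\ev(\b)$. A single edge evaluates to its load, and the empty bracketing to the empty patchwork. To obtain $\ev(\b\b')$, start with $\ev(\b)\cup\ev(\b')$ and glue at free junctions until none remains. Always take the first free junction in a fixed enumeration of the branch points.

It remains to specify the frames. A chart in a load starts at the centre or at the starting point of the upper chart of its edge. Hence every junction that arises is the centre of the upper chart $f$ of one of the edges. There we use the frame $\varphi(f)$. If an outgoing segment lies in a direction other than $\varphi(f)(0)$, we first compose with the transposition of these two directions. Thus $\ev(\b)$ depends only on $\b$ and the charts along its edges.

By Lemma \ref{small}, every $\ev(\b)$ has boundedly many charts. So if $\b$ is a product of $\b_1,\dots,\b_k$, then
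\begin{equation}\label{ev}
\rho\Big(\ev(\b),\ \bigcup_i\ev(\b_i)\Big)=O(k).
\end{equation}

The \textit{state} at a moment is the union of the tail and the evaluation of the term. The \textit{sweep} of $q$ is the sequence of its states.

\begin{lemma}\label{step}
Consecutive states of a sweep are at bounded distance.
\end{lemma}

\begin{proof}
By Lemma \ref{term}(1), the two terms are products of the same boundedly many subterms and of the edges that lie on only one of the two paths. By (\ref{ev}), it suffices to compare the tails together with the loads of those edges. This was done in Lemma \ref{local} and in Section 4.2.
\end{proof}

For $\gamma\in G$, number the moments of its single side $0,\dots,n(\gamma)$. Glue the state at moment $t$ at free junctions until none remains, with any admissible frames. By Lemma \ref{small}, boundedly many gluings produce an element $\Theta(\gamma,t)\in G$. We have $\Theta(\gamma,0)=\gamma$ and $\Theta(\gamma,n(\gamma))=1$. Put $\Theta(\gamma,t)=1$ for $t>n(\gamma)$.

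By Lemma \ref{step}, $G$ is generated by a $\rho$-ball, so $G$ is finitely generated. Let $\dist$ be a word metric on $G$.

\section{Comparison of sweeps}

Two sweeps are \textit{$C$-matched} if, after at most $C$ moments are deleted from each, the remaining moments correspond in order and corresponding states are at distance at most $C$.

\begin{lemma}\label{label}
Let $h$ be a chart and $b\in B$, with neither $h$ nor $hb$ flat. Then the sweeps of corresponding sides of $h$ and $hb$ are $C$-matched for a bounded $C$.
\end{lemma}

\begin{proof}
Identify sides by their images. By Lemma \ref{flat}, the two finite trees agree except below at most two branch nodes that are flat for only one of $h,hb$. By Lemma \ref{kappa}(4), boundedly many moments are affected. Delete them, and match the others by their side and kind.

Fix a matched moment, with path $q_0,\dots,q_n$. Let $q_0,\dots,q_m$ be the sides on it that belong to axial nodes of $h$. Then $q_{m+1}$, if present, is lateral, and from $q_{m+2}$ on the charts are the same for $h$ and $hb$. The path $q_0,\dots,q_m$ consists of spine edges, then at most one switch, then arc edges, where any of these parts may be absent.

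Let $\b$ and $\b'$ be the bracketings of the spine part and the arc part. They are the same for $h$ and $hb$. For $\b$ this holds because $\nu(hb)=\nu(h)$. For $\b'$ it holds because flatness of segment nodes is unchanged, so the run and its current time are the same.

Apply Lemma \ref{tour}(2) at most twice to the contracted tree to pass to $q_{m+1}$, and Lemma \ref{term}(2) once to pass to $q_{m+2}$. It follows that each of the two terms is at bounded distance from a product of $\b$, $\b'$, at most three single edges, and the term computed in $T(q_{m+2})$ if $n\geq m+2$. By (\ref{ev}), we may compare these factors separately.

The last factor and its evaluation are identical for $h$ and $hb$. The loads of the single edges and the tails differ by boundedly many labels, by (\ref{b}) and (\ref{equiv}). It remains to compare the evaluations of $\b$ and $\b'$.

Let $L$ be the image of the axis under $h$. For an interior branch point $z$ of $L$, let $\varphi_z$ be the frame of the node of $h$ centred at $z$. For $hb$ this frame is $\varphi_z\pi$. Define an operation $g\mapsto g^*$ on two kinds of charts:
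\begin{itemize}
\item if $g$ sends the axis into $L$, put $g^*=gb$;
\item if $g$ is a branch chart starting at $z$ in direction $\varphi_z\pi(x)$, where $x\neq0$, put $g^*=g\a_x$.
\end{itemize}
All charts in the loads of the edges of $\b$ and $\b'$ are of these two kinds. By (\ref{b}) and (\ref{equiv}), the operation turns the loads for $h$ into the loads for $hb$.

The two evaluations glue at the same junctions in the same order. At a junction $z$, the incoming chart and the chart in direction $\varphi_z(0)$ are of the first kind, and the others are of the second kind. So no transposition is needed, and gluing with the frame $\varphi_z$ gives a chart $g$ of the first kind. By (\ref{b}), gluing the starred charts with the frame $\varphi_z\pi$ gives exactly $gb=g^*$.

By induction, the evaluations of $\b$ and $\b'$ for $hb$ are the starred evaluations for $h$. Each has boundedly many charts, so they are at bounded distance.
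\end{proof}

\begin{lemma}\label{fellow}
For each $\xi\in G$ there is a constant $C_\xi$ such that the sweeps of $\gamma$ and $\gamma'=\gamma\xi$ are $C_\xi$-matched for all $\gamma\in G$.
\end{lemma}

\begin{proof}
In this proof, bounds may depend on $\xi$. By (\ref{pieces}), $\D$ is subdivided into the images of boundedly many nodes $h$ of $\gamma$, called \textit{pieces}, each corresponding to a node $h'\in hB$ of $\gamma'$. All these nodes have bounded depth. The sides of the pieces occur in the same order for $\gamma$ and $\gamma'$, namely the order of the depth-first walk in $\D$.

For a side $q$ of a piece, let $\Pi(q)$ be the union of the loads on the path from $\gamma$ to $q$. Loads are defined below flat charts too, so this makes sense even if $q\notin T(\gamma)$. Define $\Pi'(q)$ similarly for $\gamma'$. We claim that $\rho(\Pi(q),\Pi'(q))$ is bounded.

Indeed, split the charts of $\Pi(q)$ down to the pieces, leaving those of the form $g\nat$ intact. The recursive formula for $g\dn$ holds up to bounded distance for flat $g$ as well, since then $g$ and its children are at bounded distance from their modified versions. So $\Pi(q)$ is at bounded distance from the patchwork outside $U(q)$ consisting of:
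\begin{itemize}
\item each piece $h$ with no side before $q$;
\item $h\dn$ for each segment piece $h$ with only its down side before $q$;
\item $\kappa(R)$ for each maximal branch $R$ made of pieces whose sides all come before $q$.
\end{itemize}
For $\gamma'$ this patchwork changes only by labels, by (\ref{equiv}). The claim follows.

We now match the moments. Suppose first that neither $h$ nor $h'$ is flat. Then each side $q$ of this piece lies in both finite trees, and we match its moments by Lemma \ref{label}. By Lemma \ref{term}(2) and (\ref{ev}), a state of the sweep of $\gamma$ at such a moment is at bounded distance from the union of $\Pi(q)$ and the state of the sweep of $q$. The same holds for $\gamma'$. So matched states are at bounded distance.

Suppose next that $h$ is a branch piece and one of $h,h'$ is flat. By Lemmas \ref{flat} and \ref{kappa}(4), boundedly many moments lie at or below this piece. Delete them. Delete also all remaining entries and exits at or above the pieces, which are boundedly many.

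What is left are carry moments at leaves lying at or above the pieces. Such a leaf is the up side of a flat segment node, which begins with a flat segment piece $h$. Conversely, let $h$ be a flat segment piece whose image is the cell $vs^k$, with $v$ not ending in $s$. Consider its highest flat ancestor in $\gamma$, possibly $h$ itself. If this is a segment node starting at the same point as $h$, its carry moments have the tails $\kappa_{vs^i}$ for $i\leq k'$, where $k-k'$ is bounded. Otherwise $k$ is bounded, by Lemma \ref{kappa}(4) or directly from the address of $h$. The same alternatives hold for $h'$ in $\gamma'$.

So, after deleting boundedly many of these carry moments, we may match those with equal tails. The path from the leaf to $h^+$ has empty loads. Hence the two states are at bounded distance from the unions of the common tail with $\Pi(h^+)$ and with $\Pi'(h^+)$, and so from each other.

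The matching follows the order of the sides of the pieces, so it preserves order.
\end{proof}

Applying Lemmas \ref{step} and \ref{fellow} to a finite generating set gives a constant $C$ such that, for all $\gamma,\gamma'\in G$ and $t,t'\in\N$,
\begin{equation}\label{lip}
\begin{aligned}
|n(\gamma)-n(\gamma')|&\leq C\dist(\gamma,\gamma'),\\
\dist(\Theta(\gamma,t),\Theta(\gamma',t'))&\leq C\big(\dist(\gamma,\gamma')+|t-t'|\big).
\end{aligned}
\end{equation}

\section{A lower bound on the progress of a sweep}

\begin{lemma}\label{progress}
There is a constant $C$ such that $t\leq C\dist(\gamma,\Theta(\gamma,t))+C$ for all $\gamma\in G$ and $t\leq n(\gamma)$.
\end{lemma}

\begin{proof}
For $g\in G$, let $N(g)$ be the number of nodes of $g$ that are not very flat. By (\ref{pieces}) and Lemma \ref{flat}, multiplying $g$ on the right by a generator changes $N(g)$ by a bounded amount. So $N(g)=O(\dist(1,g))$.

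Put $\Theta=\Theta(\gamma,t)$ and $N=N(\Theta^{-1}\gamma)$. It suffices to prove $t=O(N+1)$. Call a node $f$ of $\gamma$ \textit{altered} if $\Theta^{-1}f$ is not very flat, so that there are $N$ altered nodes. An unaltered node is obtained from the node of $\Theta$ with the same centre by multiplying by an element of $B$ or $BA$, according to its type. In particular, a non-flat node is altered whenever the node of $\Theta$ with the same centre is standard.

The element $\Theta$ is obtained from the tail and the loads on the current path by gluing alone. So all these charts are nodes of $\Theta$. Let $V$ be the set of non-flat nodes of $\gamma$ with a side that has been entered by moment $t$. We divide it into three parts.

Let $V_1$ consist of the nodes in $V$ with a side on the current path. Apart from the last one, their images properly contain the image of the current chart. A node of $\Theta$ with such an image is not a node of the evaluated term. So it is one of the boundedly many nodes made by the final gluings, or a node of the tail. In the latter case the tail is some $\kappa_w$, all of whose proper descendants are standard. Hence $|V_1|\leq N+O(1)$.

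Let $V_2$ consist of the other nodes in $V$ whose up side has not been entered. Such a node $f$ is axial in a segment node $g$ for which $g\dn$ belongs to a load or to the tail. So $f\dn$ is a node of $\Theta$ with the same centre as $f$. It is not in $fB$, because the centres of the highest flat axial nodes have been moved by $\mu$. Hence $|V_2|\leq N$.

Let $V_3$ consist of the remaining nodes of $V$. All their sides have been exited. By the definitions of the loads and tails, each lies in the image of a node of $\Theta$ of the form $\kappa(R)\a$ or $\kappa_w$. The maximal nodes of this form that occur here start at $o$ or at the centre of a node in $V_1\cup V_2$, and their proper descendants are standard. Hence $|V_3|\leq N+r|V_1\cup V_2|+1$.

Thus $|V|=O(N+1)$. This bounds the number of entries and exits up to moment $t$, and the number of first carry moments at leaves.

Every other carry moment changes a tail $\kappa_{us}$ to $\kappa_u$, and each word $u$ occurs at most once. From that moment on, the cell $u$ is the image of a node of the state. This follows from Lemma \ref{kappa}(3), applied to the charts $\kappa(R)\a$ and to the children of later tails $\kappa_w$. Let $f$ be the node of $\gamma$ centred at $\s_u(c)$. If its image is not the cell $u$, then $f$ is altered. If its image is the cell $u$, then $f$ is a proper ancestor of the leaf at which the carry took place, so $f\in V$. There are therefore at most $N+|V|$ such moments.
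\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{lemma}\label{comb}
For every $r\geq2$, the group $G\times\Z$ has a quasi-geodesic combing.
\end{lemma}

\begin{proof}
Given $(\gamma,z)$, put $n=n(\gamma)$ and $H=n+\max(z,0)$. Take the path from $(\gamma,z)$ to $(1,0)$ that first moves straight up to $(\gamma,H)$ and then visits
$$(\Theta(\gamma,t),H-t),\qquad t=0,\dots,H.$$
Reverse it and extend it by a constant. By (\ref{lip}), these paths form a combing.

On each of the two parts the $\Z$-coordinate changes at unit speed. So it remains to compare a point $(\gamma,H-i)$ of the first part with a point $(\Theta(\gamma,t),H-t)$ of the second. They are $i+t$ steps apart. By Lemma \ref{progress}, their distance is at least
$$|i-t|+\min(t,n)/C-1.$$
If $t\leq2n$, then $i+t\leq|i-t|+4\min(t,n)$. If $t>2n$, then $z>0$, so $i\leq n<t/2$ and $i+t\leq3|i-t|$. In both cases the distance is bounded below by a linear function of $i+t$.
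\end{proof}

Let $A_0\leq A$ and $B_0\leq B$ be subgroups such that all the permutations $\a_x$ occurring in elements of $B_0$ lie in $A_0$. The group $\Lambda=\langle A_0,B_0\rangle\leq G$ permutes the cells $w$ with $w$ a word over $X$. Let $\overline\Lambda$ be the resulting group of automorphisms of the rooted tree of words over $X$.

\begin{lemma}\label{embed}
Suppose some homomorphism $\chi:\overline\Lambda\to B_0$ kills the image of $A_0$ and sends the image of each $b\in B_0$ to $b$. Then $\Lambda\cong\overline\Lambda$.
\end{lemma}

\begin{proof}
The identity $\lambda\s_s=\s_s\chi(\bar\lambda)$ holds for the generators, and hence for all $\lambda\in\Lambda$. For a word $w$ over $X$ we have $\lambda\s_w=\s_{\bar\lambda(w)}\lambda_w$, where $\lambda_w\in\Lambda$ induces the section of $\bar\lambda$ at $w$. If $\bar\lambda=1$, then every $\bar\lambda_w$ is trivial, and so $\lambda\s_{ws}=\s_{ws}$. The cells $ws$ contain all branch points, so $\lambda=1$.
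\end{proof}

We now prove Theorem \ref{main}. The first Grigorchuk group acts on binary words. It is generated by the involution $a$ that changes the first digit, together with
$$b_1=(a,b_2),\qquad b_2=(a,b_3),\qquad b_3=(1,b_1).$$
Take $r=8$, and identify $X$ with the binary words of length three so that the letter $0$ is the word $111$. Then $a$ acts as an element of $A$. Each $b_i$ fixes the letter $111$ and has section $b_i$ there, and its sections at the other letters are $1$ or $a$. So $b_i$ is induced by an element of $B$.

Let $A_0=\langle a\rangle$, and let $B_0$ be the Klein group $\{1,b_1,b_2,b_3\}$. Then $\overline\Lambda$ is the Grigorchuk group. Its abelianization is $A_0\times B_0$ (see [3]), so Lemma \ref{embed} embeds it in $G$.

For the Gupta--Sidki $p$-group take $r=p$. Let $a\in A$ be the cycle $x\mapsto x+1$, and let $b\in B$ be given by $\pi=1$, $\a_1=a$, $\a_2=a^{-1}$ and $\a_x=1$ otherwise. With $A_0=\langle a\rangle$ and $B_0=\langle b\rangle$, the group $\overline\Lambda$ is the Gupta--Sidki group. Its abelianization is again $A_0\times B_0$ (see [3]), so it embeds in $G$.

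In both cases $\Gamma$ embeds in $G\times\Z$, and Lemma \ref{comb} completes the proof of Theorem \ref{main}.

For Corollary \ref{cor}, the group $G\times\Z$ is of type $F_\infty$ and has at most quadratic Dehn function by [1] and [8]. It contains $\langle\mu\rangle\times\Z\cong\Z^2$, so it is not hyperbolic and its Dehn function is exactly quadratic. Finally, the map $(g,t)\mapsto p_g(t)$ is coarsely Lipschitz, and $T_g$ is at most linear in the length of $g$. Its ultralimit therefore contracts each asymptotic cone to the base point. \qed

\section{References}

[1] J. M. Alonso, \textit{Combings of groups}, Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer (1992), 165--178.

[2] S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup, \textit{Maintaining information in fully dynamic trees with top trees}, ACM Trans. Algorithms 1 (2005), 243--264.

[3] L. Bartholdi, R. I. Grigorchuk, Z. \v{S}uni\'c, \textit{Branch groups}, Handbook of Algebra 3, North-Holland (2003), 989--1112.

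[4] L. Bartholdi, V. A. Kaimanovich, V. Nekrashevych, \textit{On amenability of automata groups}, Duke Math. J. 154 (2010), 575--598.

[5] J. Belk, B. Forrest, \textit{Rearrangement groups of fractals}, Trans. Amer. Math. Soc. 372 (2019), 4509--4552.

[6] J. Burillo, S. Cleary, M. I. Stein, \textit{Metrics and embeddings of generalizations of Thompson's group $F$}, Trans. Amer. Math. Soc. 353 (2001), 1677--1689.

[7] W. Dison, M. Elder, T. R. Riley, R. Young, \textit{The Dehn function of Stallings' group}, Geom. Funct. Anal. 19 (2009), 406--422.

[8] D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson, W. P. Thurston, \textit{Word Processing in Groups}, Jones and Bartlett (1992).

[9] D. S. Farley, \textit{Finiteness and CAT(0) properties of diagram groups}, Topology 42 (2003), 1065--1082.

[10] \'E. Ghys, P. de la Harpe (eds.), \textit{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser (1990).

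[11] R. I. Grigorchuk, \textit{On Burnside's problem on periodic groups}, Funct. Anal. Appl. 14 (1980), 41--43.

[12] R. I. Grigorchuk, \textit{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

[13] V. S. Guba, \textit{The Dehn function of Richard Thompson's group $F$ is quadratic}, Invent. Math. 163 (2006), 313--342.

[14] N. Gupta, S. Sidki, \textit{On the Burnside problem for periodic groups}, Math. Z. 182 (1983), 385--388.

[15] J. Hou, H. Izeki, R. Ji, A. Karlsson, Y. Wu, \textit{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

[16] H. Kaplan, R. E. Tarjan, \textit{Purely functional, real-time deques with catenation}, J. ACM 46 (1999), 577--603.

[17] A. Yu. Olshanskii, M. V. Sapir, \textit{Embeddings of relatively free groups into finitely presented groups}, arXiv:math/0005112.

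[18] C. E. R\"over, \textit{Constructing finitely presented simple groups that contain Grigorchuk groups}, J. Algebra 220 (1999), 284--313.

[19] D. D. Sleator, R. E. Tarjan, \textit{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983), 362--391.

[20] M. Tarocchi, \textit{On Thompson groups for Wa\.zewski dendrites}, arXiv:2310.14660.

[21] F. Wagner, \textit{Torsion subgroups of groups with cubic Dehn function}, arXiv:2001.03261.

[22] F. Wagner, \textit{Torsion subgroups of groups with quadratic Dehn function}, arXiv:2010.05381.

\end{document}
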